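\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,times,hyperref}
\def\p{\partial}
\def\D{\mathcal{D}}
\def\N{\mathcal{N}}
\def\cL{\mathcal{L}}
\def\M{\mathcal{M}}
\def\E{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\Id{\mathrm{Id}}
\def\jt{\langle t\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The incompressible limit in 2D elastodynamics]{The global incompressible limit for 2D Hookean elastodynamics with large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
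We prove that the incompressible limit of 2D Hookean elastodynamics holds uniformly for all time, with no smallness assumption. Take any global solution of the incompressible system that disperses like a free wave, and add to its data a sound wave of any size. If the bulk modulus is large enough, the compressible solution is global and smooth, and it scatters. It converges to the sum of the two waves, uniformly on $[0,\infty)$, at a rate that is a power of the Mach number. The hypothesis holds for small solutions, for twist waves of arbitrary amplitude, and for all solutions near these. The main tools are decay estimates that are uniform in the ratio of the two wave speeds, and a modified energy that degenerates on outgoing shear waves.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Incompressible elasticity is an idealization of materials whose bulk modulus is very large. We ask whether, in two dimensions, this idealization is valid for all time. Let $x(t,X)$ be the position at time $t$ of the material point $X\in\mathbb R^2$, and let $F=\p x/\p X$. We consider the stored energy
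\begin{equation}\label{W}
W_\kappa(F)=\tfrac12|F|^2+\tfrac{\kappa^2}{2}(\det F-1)^2,\qquad \kappa\ge 8 .
\end{equation}
Shear waves travel with speed $1$, and pressure waves with speed $c=\sqrt{1+\kappa^2}$. The formal limit $\kappa=\infty$ is the incompressible Hookean material, for which Lei \cite{Lei} and Wang \cite{Wang} proved global existence for small data.

All derivatives below are Eulerian. The indices $\alpha,\beta,\lambda,i,j$ range over $\{1,2\}$, the indices $\mu,\nu$ range over $\{0,1,2\}$, and $\p_0=\p_t$. Repeated indices are summed.

\begin{lemma}\label{kin}
Let $x(t,\cdot)$ be orientation preserving diffeomorphisms with $x_{tt}=\dv_X \p_FW_\kappa$. Regard
\[
v=x_t,\quad G=F-\Id,\quad q=\kappa(1-\det F),\quad \rho=(\det F)^{-1},\quad w=x-X
\]
as functions of $(t,x)$. Let $G_1,G_2$ be the columns of $G$, and set $G_0=v$ and $\D_\mu=\p_\mu+G_\mu\cdot\nabla$. Then
\begin{equation}\label{sys}
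\left\{\begin{array}{l}
\D_0G_0-\D_\alpha G_\alpha+(\kappa-q)\nabla q=0,\\
\D_\mu G_\nu-\D_\nu G_\mu=0,\\
\D_\mu q+(\kappa-q)\dv G_\mu=0 .
\end{array}\right.
\end{equation}
Moreover,
\begin{gather}
\rho(\kappa-q)=\kappa,\qquad \p_\mu\rho+\dv(\rho G_\mu)=0,\qquad \tr G=-\kappa^{-1}q-\det G,\label{id1}\\
\p_\mu w=F^{-1}G_\mu,\qquad \nabla w-(\dv w)\Id=G+\kappa^{-1}\rho qF .\label{id2}
\end{gather}
\end{lemma}

\begin{proof}
The operators $\D_\mu$ are the coordinate derivatives in the variables $(t,X)$. Hence they commute, and $\D_\mu\det F=\det F\,\dv G_\mu$. This gives the last two lines of \eqref{sys} and the second identity in \eqref{id1}. By the Piola identity, the volumetric force is $\kappa^2\det F\,\nabla\det F=-(\kappa-q)\nabla q$, which gives the first line. The rest of \eqref{id1} is algebra. Finally, \eqref{id2} follows from $\D_\mu w=G_\mu$, from $F^{-1}=\Id-\nabla w$, and from the fact that $\rho F$ is the adjugate of $F^{-1}$.
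\end{proof}

An incompressible motion has $\det\bar F=1$ and satisfies
\begin{equation}\label{inc}
\left\{\begin{array}{l}
\p_t\bar v-\p_\alpha\bar G_\alpha+\nabla\bar\pi=\bar G_\alpha\cdot\nabla\bar G_\alpha-\bar v\cdot\nabla\bar v,\\
\p_t\bar G_\alpha-\p_\alpha\bar v=\bar G_\alpha\cdot\nabla\bar v-\bar v\cdot\nabla\bar G_\alpha,\\
\dv\bar v=\dv\bar G_\alpha=0 .
\end{array}\right.
\end{equation}

\subsection{Rewriting the system \eqref{sys}}
We set $U=(v,G,q)$ and $\bar U=(\bar v,\bar G,0)$. The components of any vector $V$ of this type are denoted by $V_0,V_1,V_2\in\mathbb R^2$ and $V_q\in\mathbb R$, and $\tr V$ is the trace of the matrix $(V_1,V_2)$. The system \eqref{sys} reads $\cL U=\N(U,U)$, where
\begin{align}
\cL V&=\big(\p_tV_0-\p_\alpha V_\alpha+\kappa\nabla V_q,\ \ \p_\mu V_\nu-\p_\nu V_\mu,\ \ \p_\mu V_q+\kappa\dv V_\mu\big),\notag\\
\N(A,B)&=\big(A_\alpha\cdot\nabla B_\alpha-A_0\cdot\nabla B_0+A_q\nabla B_q,\label{N}\\
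&\qquad A_\nu\cdot\nabla B_\mu-A_\mu\cdot\nabla B_\nu,\ \ A_q\dv B_\mu-A_\mu\cdot\nabla B_q\big)=:\mathsf A^j(A)\p_jB .\notag
\end{align}
The nonlinearity does not depend on $\kappa$. The equations that contain $\p_t$ form a symmetric hyperbolic system. The others are constraints, and they propagate because the flow of $v$ reconstructs the motion.

We always assume that the data come from a deformation, and that $w(0)$ and $v(0)$ are Schwartz functions. The classical local theory gives a unique solution in this class, which continues as long as $\|U\|_{W^{1,\infty}}$ stays bounded.

\subsection{Statement of the main result}
Let $r=|x|$ and $\omega=x/r$. Write $y^\perp=\mathsf Jy=(-y_2,y_1)$ and $\p_\theta=x^\perp\cdot\nabla$. We use the scaling field $S=t\p_t+r\p_r$ and the rotation field
\[
\Omega q=\p_\theta q,\qquad \Omega v=\p_\theta v-\mathsf Jv,\qquad \Omega G=\p_\theta G-\mathsf JG+G\mathsf J .
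\]
For $I\in\mathbb N^4$ let $U^I=\p_1^{I_1}\p_2^{I_2}S^{I_3}\Omega^{I_4}U$. With $\|\cdot\|=\|\cdot\|_{L^2(\mathbb R^2)}$, define
\begin{align*}
\M_n[U](t)&=\sum_{|I|\le n+2}\|U^I(t)\|+\jt^{1/2}\sum_{|I|\le n}\|U^I(t)\|_{L^\infty},\\
\|U(0)\|_{\mathcal H_n}&=\sum_{m\le 2n}\|\langle x\rangle^{2n}\nabla^m(w,U)(0)\| .
\end{align*}
Thus $\M_n$ is bounded when $U$ has the generalized energy bounds and the decay of a free wave.

Let $\PP$ be the Leray projection and $\QQ=1-\PP$. The \emph{sound wave} carried by the data is $U^{ac}=(u^{ac},0,p^{ac})$, where
\[
\p_tu^{ac}+c\nabla p^{ac}=0,\qquad \p_tp^{ac}+c\dv u^{ac}=0,\qquad (u^{ac},p^{ac})(0)=(\QQ v(0),q(0)).
\]

\begin{thm}
There is an absolute integer $k$ with the following property. Let $\bar U$ be a global smooth solution of \eqref{inc} which is \emph{dispersive}, in the sense that $\sup_{t\ge0}\M_{k+1}[\bar U](t)<\infty$. Let $M_0\ge\|\bar U(0)\|_{\mathcal H_k}$ be arbitrary. Then there are $\delta_0,\beta_0,K>0$ such that, whenever $\kappa$ and the data for \eqref{sys} satisfy
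\begin{equation}\label{data}
\|U(0)\|_{\mathcal H_k}\le M_0,\qquad
\delta:=\kappa^{-1/2}+\|\PP v(0)-\bar v(0)\|+\|F(0)-\bar F(0)\|\le\delta_0,
\end{equation}
the following statements hold.
\begin{enumerate}
\item[(i)] The solution $U$ is global and smooth, and $\M_{k+1}[U](t)\le K$ for all $t\ge0$. For every $n\ge k$, $\M_{n+1}[U]$ is bounded in terms of $n$, $K$ and $\|U(0)\|_{\mathcal H_n}$.
\item[(ii)] The incompressible limit holds uniformly in time:
\[
\sup_{t\ge0}\|U(t)-\bar U(t)-U^{ac}(t)\|_{H^k}\le K\delta^{\beta_0}.
\]
\item[(iii)] There is a solution $U^+$ of the linearized evolution equations such that
\[
\|U(t)-U^+(t)\|_{H^k}\le K\jt^{-1/4}.
\]
\end{enumerate}
\end{thm}

The strain and the velocity in \eqref{data} may be large. The data may also be ill-prepared: $\dv v(0)$ and the compression energy $\frac12\|q(0)\|^2$ can have any fixed size.

The next statement shows that the hypothesis on $\bar U$ is necessary, and that it holds for open sets of arbitrarily large data. A \emph{twist wave} is a motion that rotates the circle $|X|=r$ by an angle $\vartheta(t,r)$, where $\vartheta$ is a radial solution of the wave equation in $\mathbb R^{1+4}$ with $C_c^\infty$ data.

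\begin{corollary}\label{cor}
\textup{(a)} Incompressible data generate a global dispersive solution of \eqref{inc} if and only if, for all large $\kappa$, they generate global solutions of \eqref{sys} with $\M_{k+1}$ bounded uniformly in $t$ and $\kappa$.

\textup{(b)} The set of such data is open in $\mathcal H_k$, and the corresponding solutions of \eqref{inc} have $\M_n$ bounded for every $n$.

\textup{(c)} This set contains the rest state and every twist wave.
\end{corollary}

\begin{remark}
We do not decide whether \emph{every} smooth solution of \eqref{inc} is global and dispersive. That problem remains open. The theorem says that slight compressibility creates no further obstruction. We have not computed $k$ or optimized $\beta_0$.
\end{remark}

\begin{remark}
The function $\frac12(J-1)^2$ of $J=\det F$ in \eqref{W} may be replaced by any smooth $h(J)=\frac12(J-1)^2+O(|J-1|^5)$; see the appendix. The conditions $h'''(1)=h''''(1)=0$ are the quadratic and cubic null conditions for pressure waves. Without them one expects shocks, as in \cite{John}.
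\end{remark}

\subsection{Previous results}
On bounded time intervals, incompressible limits for hyperbolic systems go back to Klainerman--Majda \cite{KM} and, for ill-prepared data, to Ukai \cite{Ukai}. For viscous fluids, Danchin \cite{Danchin} showed that a global incompressible solution of any size persists at small Mach number. Our theorem is a statement of that kind for a system with no dissipation.

In 3D, small data global existence was proved by Sideris \cite{Sid1,Sid2} and Agemi \cite{Agemi} for compressible materials with a null condition, and by Ebin \cite{Ebin} for the incompressible neo-Hookean material. Sideris--Thomases \cite{ST} obtained global estimates uniform in the bulk modulus. They thereby justified the incompressible limit for small data in 3D.

In 2D, waves decay only like $t^{-1/2}$. For small incompressible data, Lei--Sideris--Zhou \cite{LSZ} proved almost global existence, and Lei \cite{Lei} and Wang \cite{Wang} proved global existence. Later works treat the vanishing viscosity limit \cite{CLLM}, the boundedness of the highest energy \cite{Cai}, and critical Besov data \cite{ZZ}. Wang \cite{Wang} points to the 2D compressible case as the next problem. For a fixed compressible material with null conditions, small data results are due to Zha \cite{Zha} under radial symmetry, and to Lai--Yin--Zhou \cite{LYZ} for a class of harmonic materials. We know of no earlier estimates in 2D that are uniform in both time and the bulk modulus, even for small data.

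\subsection{The main idea of the proof}
The central claim is that a bound for $\M_k$, however large, implies a bound for $\M_{k+1}$ that is uniform in $t$ and $\kappa$. The nonlinearity is then integrable in time, so it suffices to compare $U$ with $\bar U+U^{ac}$ on a bounded interval.

Below the top order we use weighted estimates of Klainerman--Sideris type \cite{KS}. We apply them both to $U$ and to potentials of $\rho U$; potentials also play a key role in \cite{Wang,CLLM}. This shows that the nonlinearity decays like $t^{-5/4}$, at the cost of one vector field.

The difficulty is at the top order. For incompressible waves one can use Alinhac's ghost weight \cite{Al} on the cone $r=t$, as in \cite{LSZ}. But this cone is timelike for pressure waves, so the flux through it has no sign. We use instead a multiplier that equals the outgoing null vector at $r=t$, as Morawetz's conformal multiplier does. The resulting energy does not see outgoing shear waves, and the components that it does see satisfy a nearly closed system. This multiplier produces an error of size $\kappa/t$, and an error of size $1/t$ that involves the unseen component. One correction, built from the displacement, removes both.

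The top order energy then grows at most like a power of $t$. The exponent is large, but it depends neither on the size of the solution nor on the number of vector fields. Each step down in order lowers the exponent by $1/5$, so a fixed number of steps leads to a bounded energy. Degenerate multipliers and descent schemes are familiar from Christodoulou's work on shocks \cite{Chr}.

\subsection{Outline}
Section \ref{s2} deduces part (i) of the theorem from two propositions. Section \ref{s3} contains the decay estimates. The two propositions are proved in Sections \ref{s4} and \ref{s5}. Section \ref{s6} proves parts (ii) and (iii) and Corollary \ref{cor}. The appendix treats other volumetric energies.

\section{Preliminary}\label{s2}

\subsection{Notations}
The letter $C$ denotes absolute constants, and $C_k\ge1$ depends only on $k$. The constants $K$, and those implied by $\lesssim$, may depend on $k$, $M_0$, $\bar U$ and the bootstrap constant $M$ below. No constant depends on $\kappa$ or on the time interval.

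We write $\Gamma^{\le n}V=(V^I)_{|I|\le n}$ and $\Omega^{\le1}V=(V,\Omega V)$. We also set $V_r=\omega_\alpha V_\alpha$ and $V_\theta=\omega^\perp_\alpha V_\alpha$; these subscripts are not derivatives. The invariances of \eqref{sys} give
\begin{equation}\label{comm}
\cL U^I=\N^I:=\sum_{I'+I''=I}\binom{I}{I'}\N(U^{I'},U^{I''}).
\end{equation}

We use three standard inequalities. Below, $L^p_\theta$ is the norm on the circle of radius $r$ with measure $d\theta$, and $B_R$ is the disc of radius $R$.
\begin{gather}
r^{1/2}\|f\|_{L^2_\theta}\le C\|f\|^{1/2}\|\p_rf\|^{1/2},\qquad \|f\|_{L^\infty_\theta}\le C\|\Omega^{\le1}f\|_{L^2_\theta},\label{trace}\\
\|f\|_{L^\infty(B_R)}\le C\|f\|_{L^2(B_R)}^{1/2}\|\nabla^2f\|_{L^2(B_R)}^{1/2}+CR^{-1}\|f\|_{L^2(B_R)}.\label{GN}
\end{gather}

\subsection{Null structure}
Outgoing shear and pressure waves are polarized along
\[
e_s=(-\omega^\perp,\ \omega^\perp\otimes\omega,\ 0),\qquad e_p=(\omega,\ -c^{-1}\omega\otimes\omega,\ \kappa/c).
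\]
Let $\pi_s,\pi_p$ be the orthogonal projections onto these vectors, and let $d_s(V)=|V-\pi_sV|$ and $d_p(V)=|V-\pi_pV|$. For $t\ge1$ we divide the plane into
\[
\cR_s=\{|r-t|<t/2\},\qquad \cR_p=\{|r-ct|<ct/2\},\qquad \cR_0=\mathbb R^2\setminus(\cR_s\cup\cR_p).
\]
With $\chi(y)=\max(0,1-2|y-1|)$, set
\[
\Xi_s=\Id-\chi(r/t)\pi_s,\qquad \Xi=\Xi_s-\chi(r/ct)\pi_p .
\]
These matrices commute with $\Omega$, and $|\p_r\Xi|\le C/t$. We have $\Xi=\Id$ in $\cR_0$, and
\begin{equation}\label{Xi}
|\Xi V|\sim d_s(V)+\frac{|r-t|}{t}|V|\ \text{ in }\cR_s,\qquad
|\Xi V|\sim d_p(V)+\frac{|r-ct|}{ct}|V|\ \text{ in }\cR_p .
\end{equation}
Since $\tr V=\omega\cdot V_r+\omega^\perp\cdot V_\theta$, we also have
\begin{equation}\label{ds}
d_s(V)\sim|V_0+V_r|+|V_\theta|+|V_q|+|\tr V| .
\end{equation}
The constants in \eqref{Xi} and \eqref{ds} are absolute.

\begin{lemma}\label{null}
We have $\omega_j\mathsf A^j(e_s)=0$ and $\omega_j\mathsf A^j(e_p)e_p=0$. Consequently
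\begin{align}
|\N(A,B)|&\le C d_s(A)|\nabla B|+Ct^{-1}|A||\Omega^{\le1}B|&&\text{in }\cR_s,\label{nulls}\\
|\N(A,B)|&\le C d_p(A)|\nabla B|+C|A|\big(|\Xi\nabla B|+t^{-1}|\Omega^{\le1}B|\big)&&\text{in }\cR_p.\label{nullp}
\end{align}
\end{lemma}

\begin{proof}
For $A=e_s$ we have $A_q=0$ and $A_\mu\cdot\omega=0$. For $A=e_p$ all the $A_\mu$ are multiples of $\omega$, so the last two entries of \eqref{N} cancel. The first entry is $(c^{-2}-1+\kappa^2c^{-2})\omega=0$. Now write $\p_j=\omega_j\p_r+r^{-1}\omega_j^\perp\p_\theta$.
\end{proof}

\subsection{Bootstrap assumption and proof of global existence}
We consider a solution of \eqref{sys} on $[0,T]$ such that
\begin{equation}\label{boot}
\|U(0)\|_{\mathcal H_k}\le M_0,\qquad \sup_{0\le t\le T}\M_k[U](t)\le M,\qquad |q|\le\kappa/2 .
\end{equation}
In particular $2/3\le\rho\le2$. Neither $M_0$ nor $M$ is small.

\begin{proposition}[Energy estimate]\label{P1}
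There is an absolute integer $k_0$ such that, if $k\ge k_0$ and \eqref{boot} holds, then on $[0,T]$
\begin{gather}
\M_{k+1}[U](t)\le K,\qquad \sum_{|I|\le k+2}\|\N^I(t)\|\le K\jt^{-5/4},\label{P1a}\\
\M_k[U](t)\le C_k\M_k[U](s)+Ks^{-1/4}\quad\text{for }1\le s\le t.\label{P1b}
\end{gather}
\end{proposition}

\begin{proposition}[Comparison]\label{P2}
Let $k=k_0$. Assume \eqref{boot}, let $\bar U$ be dispersive, and let $\delta$ be as in \eqref{data}. Then $\M_{k+1}[U^{ac}]\le C_kM_0$, and on $[0,T]$
\[
\|U(t)-\bar U(t)-U^{ac}(t)\|\le K\delta\jt^K .
\]
\end{proposition}

\begin{proof}[Proof of part \textup{(i)} of the Main Theorem]
Take $k=k_0$ and
\[
M_1=\sup_t\M_k[\bar U]+C_kM_0+1,\qquad M=2(C_kM_1+1).
\]
If $\delta_0$ is small, then $\kappa\ge2M$, so the last condition in \eqref{boot} follows from the second. Assumption \eqref{boot} holds for small $T$. By continuity it suffices to show that it implies $\M_k[U]\le M/2$. Fix $T_0\ge1$ such that $KT_0^{-1/4}\le1$, with $K$ from \eqref{P1b}.

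Let $E=U-\bar U-U^{ac}$. For fixed $t$, apply to $E$ a translation, a rotation, and a space-time dilation with factor in $[1/2,1]$. The result at time $t$ is an $L^2$-valued function of the four group parameters. By the two propositions its size is at most $K\delta\jt^K$, and its derivatives of order at most $k+3$ are bounded by $K$. Interpolation in the group parameters gives
\[
\|\Gamma^{\le k+2}E(t)\|\lesssim(\delta\jt^K)^{1/(k+3)}.
\]
Hence, for $\delta_0$ small, Sobolev embedding gives $\M_k[U]\le M_1$ for $t\le\min(T,T_0)$. For $t\ge T_0$, \eqref{P1b} gives $\M_k[U]\le C_kM_1+1=M/2$.

So the solution is global. The higher order bounds follow by applying Proposition \ref{P1} with $k_0,k_0+1,\dots$ in turn.
\end{proof}

\section{Decay Estimates}\label{s3}

\subsection{Linear decay estimates}
The first lemma is a form of the Klainerman--Sideris estimate \cite{KS}, with the dependence on the speed made explicit.

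\begin{lemma}\label{ac}
Let $a\ge1$ and $\tau=at$. Suppose that $\operatorname{curl}u=0$ and $(\p_tu+a\nabla p,\ \p_tp+a\dv u)=f$. Put $R=|\Gamma^{\le1}(u,p)|+t|f|$. Then
\begin{gather}
\tau|\p_ju-\omega\,\p_jp|+|\tau-r||\nabla p|\le CR\quad\text{for }r\ge\tau/2,\label{ac1}\\
\|\nabla(u,p)\|_{L^2(B_{r_1})}\le C(r_2-r_1)^{-1}\|R\|_{L^2(B_{r_2})}\quad\text{for }r_1<r_2\le3\tau/4,\label{ac2}\\
\|(u,p)\|_{L^\infty}\le C\langle\tau\rangle^{-1/2}\big(\|\Gamma^{\le2}(u,p)\|+t\|\nabla f\|\big).\label{ac3}
\end{gather}
\end{lemma}

\begin{proof}
The matrix $\nabla u$ is symmetric and $r\,\omega^\perp\cdot\nabla u=O(R)$. Therefore
\[
r\,|\nabla u-(\dv u)\,\omega\otimes\omega|\le CR .
\]
Substituting $t\p_t=S-r\p_r$ in the equations, we get
\[
\tau\nabla p-x\dv u=O(R),\qquad \tau\dv u-r\p_rp=O(R).
\]
Adding and subtracting the radial components, and using $\p_\theta p=O(R)$, we find
\[
(\tau+r)|\nabla p-\omega\dv u|+|\tau-r|\big(|\nabla p|+|\dv u|\big)\le CR .
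\]
This proves \eqref{ac1}. It also proves \eqref{ac2}, by the div-curl identity applied to $u$ times a cutoff function.

Estimate \eqref{ac3} is Sobolev's inequality if $\tau\le1$. If $\tau\ge1$, use \eqref{trace} for $r\ge\tau/2$. In $B_{\tau/2}$ use \eqref{GN}, together with \eqref{ac2} for $\p_j(u,p)$.
\end{proof}

\begin{lemma}\label{lin}
For any $V$ and any $t\ge1$,
\begin{align}
\|\Xi\nabla V\|&\le Ct^{-1}\|(V,SV,\Omega V)\|+C\|\cL V\|,\label{lin1}\\
\|\nabla^2V\|_{L^2(B_{t/2})}&\le Ct^{-2}\|\Gamma^{\le2}V\|+C\|\Gamma^{\le1}\cL V\|.\label{lin2}
\end{align}
\end{lemma}

\begin{proof}
Let $\varpi=(V_1)_2-(V_2)_1$. Then $\p_\alpha V_\alpha=(\dv V_1,\dv V_2)+\nabla^\perp\varpi$. Hence the pairs
\begin{equation}\label{pairs}
\big((\PP V_0)^\perp,\varpi\big)\qquad\text{and}\qquad(\QQ V_0,p),\quad p=cV_q/\kappa,
\end{equation}
satisfy the hypotheses of Lemma \ref{ac}, with $a=1$ and $a=c$ respectively, and with $\|f\|\le C\|\cL V\|$. The proofs of \eqref{ac1} and \eqref{ac2} use only the fields $S$ and $\Omega$. Write $\equiv$ for equality up to an error whose $L^2$ norm is bounded by the right side of \eqref{lin1}.

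Consider first the region $r\ge t/2$. The constraints give
\[
\omega^\perp_\alpha\p_jV_\alpha\equiv r^{-1}\p_\theta V_j\equiv0,\qquad \p_j\tr V\equiv\dv V_j\equiv-c^{-1}\p_jp .
\]
Hence $\p_jV_\alpha\equiv(\omega^\perp\p_j\varpi-c^{-1}\omega\,\p_jp)\omega_\alpha$. By \eqref{ac1} and \eqref{ac2},
\[
\p_jV_0\equiv\omega\,\p_jp-\omega^\perp\p_j\varpi,\qquad (1-\chi(r/t))\nabla\varpi\equiv0,\qquad(1-\chi(r/ct))\nabla p\equiv0 .
\]
Thus $\p_jV\equiv(\p_j\varpi)e_s+(\p_jp)e_p$, and $\Xi\p_jV\equiv0$.

In the interior, \eqref{ac2} controls the gradients of both pairs. It therefore controls the divergence of each row of $(V_1,V_2)$, while the curl of each row is part of $\cL V$. Let $\mathbf V=(\PP V_0,\QQ V_0,V_1,V_2,V_q)$. A cutoff and the div-curl identity give, for $y\in\{1/2,5/8\}$,
\[
\|\nabla\mathbf V\|_{L^2(B_{yt})}\le Ct^{-1}\|(\mathbf V,S\mathbf V,\Omega\mathbf V)\|_{L^2(B_{(y+1/8)t})}+C\|\cL V\| .
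\]
This completes \eqref{lin1}. To obtain \eqref{lin2}, apply the last inequality to $\p_jV$ with $y=1/2$, and then to $V,SV,\Omega V$ with $y=5/8$.
\end{proof}

\subsection{Nonlinear decay estimates}
From now on we assume \eqref{boot} with $k\ge8$, and we set
\[
N=2k-2,\qquad X_n(t)=1+\sup_{s\le t}\sum_{|I|\le n}\|U^I(s)\| .
\]
We call $U^I$ \emph{low} if $|I|\le k-1$. In a product of total order at most $N$, all factors but one are low.

Let $\Phi$ be a polynomial in $U$ and $\rho$, with coefficients bounded uniformly in $\kappa$, whose monomials are at least quadratic in $U$. Since $\rho=(1-q/\kappa)^{-1}$, the Leibniz rule gives
\begin{equation}\label{prod}
\|\Phi^I\|\lesssim\jt^{-1/2}X_{|I|},\qquad |I|\le N .
\end{equation}

\begin{lemma}\label{dec}
Let $1\le t\le T$ and $n\le N-1$. Let $|I|,|I'|,|I''|\le n$, and suppose that $U^{I'}$ or $U^{I''}$ is low. Then
\begin{gather}
\|\Xi U^I\|\lesssim t^{-1/2}X_{n+1},\qquad \|\Xi\nabla U^I\|\lesssim t^{-1}X_{n+1},\label{d1}\\
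\|\N(U^{I'},U^{I''})\|\lesssim t^{-5/4}X_{n+1}.\label{d2}
\end{gather}
Moreover, for $|I|\le k$ and $|I'|\le k-1$,
\begin{align}
|\Xi U^I|&\lesssim t^{-5/4},&|\Xi\nabla U^{I'}|&\lesssim t^{-3/2}&&\text{for }r\ge t/2,\label{d3}\\
|U^I|&\lesssim t^{-3/4},&|\nabla U^{I'}|&\lesssim t^{-9/8}&&\text{for }r\le t/2.\label{d4}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: potentials.} Let $W=\rho U$. By \eqref{id1},
\[
\rho\D_\mu f=\p_\mu(\rho f)+\dv(\rho G_\mu f),\qquad \rho q=\kappa(\rho-1),\qquad \kappa q=\kappa\rho q-\rho q^2 .
\]
Multiplying \eqref{sys} by $\rho$ therefore gives $\cL W=\p_jQ_j$, where $Q_j$ is $\rho$ times a quadratic form in $U$ that does not depend on $\kappa$. Then $\cL W^I=\p_jQ_j^I$, and \eqref{prod} applies to $Q_j$ and to $W-U$.

Fix $t$ and let $\mathsf m=(t^{-2}-\Delta)^{-1/2}$. We have
\[
\|\mathsf mf\|\le t^{1/2}\|f\|_{\dot H^{-1/2}}\le Ct^{1/2}\|f\|_{L^{4/3}}\le Ct^{1/2}\|\langle x\rangle f\| .
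\]
The energy inequality on $[0,t]$, with this fixed multiplier, yields
\[
\|\mathsf mW^I(t)\|\lesssim t^{1/2}+\int_0^t\|Q^I\|\,ds\lesssim t^{1/2}X_{|I|},\qquad |I|\le N .
\]
Now write $W^I=t^{-2}\mathsf m^2W^I-\p_j(\mathsf m^2\p_jW^I)$. The first term has norm at most $t^{-1}\|\mathsf mW^I\|$. For the second, apply \eqref{lin1} to $V=\mathsf m^2\p_jW^I$. The symbols of $\mathsf m^2\p_j$ and of its commutators with $S$ and $\Omega$ are bounded by $C$ times that of $\mathsf m$. Also $\|\cL V\|\le C\|Q^I\|$. This proves the first estimate in \eqref{d1}.

\emph{Step 2: the gradient.} By \eqref{boot}, $\|\N^I\|\lesssim t^{-1/2}X_{n+1}$. So \eqref{lin1} gives the preliminary bound $\|\Xi\nabla U^I\|\lesssim t^{-1/2}X_{n+1}$. Then \eqref{trace} gives $|\Xi U^I|\lesssim t^{-1}$ for $r\ge t/2$ and $|I|\le k$.

Let $A=U^{I'}$ and $B=U^{I''}$. By Lemma \ref{null},
\begin{equation}\label{pt}
|\N(A,B)|\lesssim
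\begin{cases}|\Xi A||\nabla B|+|A||\Xi\nabla B|+t^{-1}|A||\Omega^{\le1}B|,&r\ge t/2,\\
|\Xi A||\Xi\nabla B|,&r\le t/2.\end{cases}
\end{equation}
Placing the low factor in $L^\infty$ gives $\|\N(A,B)\|\lesssim t^{-1}X_{n+1}$. A second use of \eqref{lin1} completes \eqref{d1}.

Now \eqref{d3} follows from \eqref{d1} and \eqref{trace}, since $X_{k+2}\lesssim1$. Similarly, \eqref{GN} gives
\begin{equation}\label{int}
\|U^I\|_{L^\infty(B_{t/2})}\lesssim t^{-3/4}X_{|I|+2},\qquad \|\nabla U^I\|_{L^\infty(B_{t/2})}\lesssim t^{-1}X_{|I|+3},
\end{equation}
provided that the index of $X$ is at most $N$.

\emph{Step 3: the nonlinearity.} We return to \eqref{pt}. With the low factor in $L^\infty$, every term is now bounded by $t^{-5/4}X_{n+1}$, except for $|\Xi A||\nabla B|$ in $r\ge t/2$ when $B$ is low. For that term, \eqref{trace} and \eqref{d1} give the bound
\[
\sup_{r\ge t/2}\|\Xi A\|_{L^2_\theta}\;\|\Omega^{\le1}\nabla B\|\lesssim t^{-1/2}\,t^{-1/4}\,t^{-1/2}X_{n+1}.
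\]
This proves \eqref{d2}.

Finally, if $U^{I'}$ is low, \eqref{lin2} and \eqref{d2} give $\|\nabla^3U^{I'}\|_{L^2(B_{t/2})}\lesssim t^{-5/4}$. By \eqref{GN} and \eqref{d1}, this completes \eqref{d4}.
\end{proof}

By \eqref{boot}, \eqref{Xi} and \eqref{d3}, a low factor $B$ satisfies
\begin{equation}\label{wt}
|\nabla B|\lesssim t^{-1/2}\langle t-r\rangle^{-1}\ \text{ in }\cR_s,\qquad |\nabla B|\lesssim t^{-1/2}\langle t-r/c\rangle^{-1}\ \text{ in }\cR_p .
\end{equation}

Define the part of the top order norm that ignores outgoing shear waves:
\[
X^g(t)=\sum_{|I|\le N}\|\Xi_sU^I(t)\| .
\]
Using $\rho=1+\rho q/\kappa$, we can split $\Phi$ in \eqref{prod} into a quadratic form and terms that are at least cubic. We call $\Phi$ \emph{null} if it is equivariant under rotations and its quadratic part vanishes at $e_s$. In that case the polarized quadratic part is $O(|\Xi_sA||B|+|A||\Xi_sB|)$ in $\cR_s$. Outside $\cR_s$ we have $\Xi_s=\Id$. So \eqref{boot} and \eqref{d3} give
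\begin{equation}\label{prod2}
\|\Phi^I\|\lesssim t^{-1/2}X^g+t^{-1}X_N,\qquad |I|\le N .
\end{equation}
The expressions $\det G$, $F^{-1}G_\mu-G_\mu$ and $\rho qF-q\,\Id$ are null.

\section{Energy Estimate}\label{s4}

In this section we prove Proposition \ref{P1}. The main step is the following lemma.

\begin{lemma}\label{top}
There is an absolute integer $\gamma\ge1$ such that \eqref{boot} implies $X_N(t)\lesssim\jt^{\gamma+3/5}$.
\end{lemma}

\subsection{The usual energy estimate}
Fix $|I|\le N$. Let $V=U^I$ and $p=V_q$. Let $z=\p_1^{I_1}\p_2^{I_2}(S-1)^{I_3}\Omega^{I_4}w$, so that $\p_\mu z=(\p_\mu w)^I$. By \eqref{comm},
\begin{equation}\label{V}
\left\{\begin{array}{l}
\D_0V_0-\D_\alpha V_\alpha+(\kappa-q)\nabla p=f,\\
\D_\mu V_\nu-\D_\nu V_\mu=f_{\mu\nu},\\
\D_\mu p+(\kappa-q)\dv V_\mu=f_\mu,
\end{array}\right.
\end{equation}
where $\mathbf f=(f,f_{\mu\nu},f_\mu)$ is the sum of the terms in \eqref{comm} with $I'\ne0$.

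By \eqref{id1}, the fields $\D_\mu$ preserve the measure $\rho\,dxdt$, and $\rho(\kappa-q)$ is constant. Hence $\frac d{dt}\|\sqrt\rho\,V\|\le C\|\mathbf f\|$. Clearly $\|\mathbf f\|+\|\p_tz\|\lesssim X_N$, so $X_N$ and $\|z\|$ are bounded on any fixed interval $[0,t_1]$. We take $t_1$ large in terms of $k,M,M_0$, and assume from now on that $t\ge t_1$. In particular $|U|$ is smaller than any prescribed absolute constant.

Use \eqref{d2} for the terms of $\mathbf f$ with $I'\ne I$, and \eqref{nulls} for the term with $I'=I$. This gives
\begin{equation}\label{usual}
X_N(t)\lesssim1+\int_{t_1}^t\big(s^{-1/2}X^g+s^{-5/4}X_N\big)\,ds .
\end{equation}

\subsection{Construction of the modified energy}
Fix $b_0\in C_c^\infty((\frac12,\frac32))$ with $0\le b_0\le1$ and $1-b_0(y)\sim(y-1)^2$ on that interval. Set
\[
b=b_0(r/t),\qquad \ell=\sqrt{1-b^2},\qquad Y=b\,\omega,\qquad Y^0=1,\qquad \Pi=\Id-(1-\ell)\,\omega\otimes\omega .
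\]
Then $\Pi^2=\Id-Y\otimes Y$, and $\Pi$ is a Lipschitz function of $x/t$. Outside $\cR_s$ we have $Y=0$ and $\Pi=\Id$. In $\cR_s$, with $d=|r-t|/t$, we have $\ell\sim d$ and $|\p_\mu b|\le Cd/t$.

Let $\psi$ be a smooth function of $r/ct$ that equals $1$ for $r\le ct/4$ and $0$ for $r\ge ct/2$. The correction is
\[
\zeta=\zeta_0+\frac{\psi}{2t}\,\PP z,\qquad \zeta_0=z\dv Y-z\cdot\nabla Y .
\]
The new unknown is $\mathcal V=(Z,H,p)$, where
\[
Z=Y^\mu V_\mu+\zeta,\qquad H_\beta=\Pi^{\beta\lambda}V_\lambda .
\]
Note that $\mathcal V=V$ for $r\ge ct/2$.

We put a ghost weight on the fast cone only:
\[
\mathsf w=\exp\Big(\Lambda\big(\tfrac\pi2+\arctan(r/c-t)\big)\Big).
\]
The constant $\Lambda=\Lambda(k,M,M_0)$ is chosen below, and we take $t_1\ge2\Lambda$. Then $\mathsf w\ge1$ everywhere, and $\mathsf w\le3$ for $r\le ct/2$. Define
\[
e_I^2=\int\rho\,\mathsf w|\mathcal V|^2dx+t^{-2}\|z\|^2,\qquad e^2=\sum_{|I|\le N}e_I^2,\qquad \E=e+t^{-3/5}X_N .
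\]
To keep track of absolute constants, we let $\cO$ stand for any function such that
\[
\|\cO\|\le Ce_I+Kt^{-1/10}\E .
\]

\begin{lemma}\label{coer}
We have $X^g\lesssim\E$. Each of the functions
\[
\Xi_sV,\qquad \p_\mu z-V_\mu,\qquad (\p_t+Y\cdot\nabla)z,\qquad \p_\mu\QQ z
\]
is $\cO$, and so is $\Phi^I$ for every null $\Phi$.
\end{lemma}

\begin{proof}
We have $\|\zeta\|\le Ce_I$ and $|H|^2=|V_\theta|^2+\ell^2|V_r|^2$. By \eqref{Xi}, \eqref{ds} and \eqref{id1},
\[
|\Xi_sV|\le C\big(|Y^\mu V_\mu|+|H|+|p|+|(\det G)^I|\big).
\]
So \eqref{prod2} gives $\|\Xi_sV\|\le Ce_I+K(t^{-1/2}X^g+t^{-1}X_N)$. Summing over $I$ and taking $t_1$ large, we get $X^g\lesssim\E$. Hence $\Xi_sV$ and $\Phi^I$ are $\cO$.

By \eqref{id2} and \eqref{id1}, $\p_\mu z-V_\mu$, $(\p_t+Y\cdot\nabla)z$ and $\dv z$ are then $\cO$. The last of these controls $\nabla\QQ z$. Finally, the field $Y\cdot\nabla z+\zeta_0-Y\dv z=\p_j(Y^jz-z_jY)$ is divergence free. Therefore
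\[
\p_t\QQ z=\QQ\big[(\p_t+Y\cdot\nabla)z+\zeta_0-Y\dv z\big]=\cO .\qedhere
\]
\end{proof}

Let $\D_\pm=\D_0\pm Y^\alpha\D_\alpha$. Contracting \eqref{V} with $Y$ and $\Pi$, we obtain the symmetric system
\begin{equation}\label{good}
\left\{\begin{array}{l}
\D_-Z-\Pi^{\alpha\beta}\D_\alpha H_\beta+(\kappa-q)\nabla p=R_1+(f+Y^\beta f_{0\beta}),\\
\D_+H_\beta-\Pi^{\alpha\beta}\D_\alpha Z=R_{2\beta}+\Pi^{\alpha\beta}Y^\mu f_{\mu\alpha},\\
\D_+p+(\kappa-q)\dv Z=R_3+Y^\mu f_\mu,
\end{array}\right.
\end{equation}
where
\begin{align*}
R_1&=\D_-\zeta+(\D_-Y^\lambda)V_\lambda-\Pi^{\alpha\beta}(\D_\alpha\Pi^{\beta\lambda})V_\lambda,\\
R_{2\beta}&=(\D_+\Pi^{\beta\lambda})V_\lambda-\Pi^{\alpha\beta}(\D_\alpha Y^\lambda)V_\lambda-\Pi^{\alpha\beta}\D_\alpha\zeta,\\
R_3&=(\kappa-q)\big(\dv\zeta+V_\beta\cdot\nabla Y^\beta\big).
\end{align*}
We write the right side of \eqref{good} as $R+\mathbf g$. The term $R$ is supported in $r\le ct/2$.

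\subsection{Key cancellations}

\begin{lemma}\label{Rest}
We have $R=t^{-1}\cO$.
\end{lemma}

\begin{proof}
\emph{The term $R_3$.} Let $\mathbf e_\beta$ be the coordinate vectors. By direct computation and \eqref{id2},
\[
\dv\zeta_0=-(\p_\beta z-\mathbf e_\beta\dv z)\cdot\nabla Y^\beta=-V_\beta\cdot\nabla Y^\beta-\kappa^{-1}(\rho qF)^I_\beta\cdot\nabla Y^\beta .
\]
The term of size $\kappa/t$ therefore cancels, and
\[
R_3=\frac{\kappa-q}{\kappa}\Big(\frac{\kappa}{2t}\nabla\psi\cdot\PP z-(\rho qF)^I_\beta\cdot\nabla Y^\beta\Big).
\]
This is $t^{-1}\cO$, because $\kappa|\nabla\psi|\le C/t$ and $(\rho qF)^I=p\,\Id+\cO$.

\emph{The terms $R_1$ and $R_2$.} Write
\[
\zeta=\mathsf Mz-\frac\psi{2t}\QQ z,\qquad \mathsf M=\Big(\dv Y+\frac\psi{2t}\Big)\Id-\nabla Y .
\]
Here $|\mathsf M|\le C/t$ and $|\p_\mu\mathsf M|\le C/t^2$. In $\cR_s$, \eqref{d3} gives $|\Xi U||V|=\cO$. Hence
\[
(G_\mu)_jV_j=(G_\mu\cdot\omega)V_r+(G_\mu\cdot\omega^\perp)V_\theta=\cO
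\]
on the whole plane. By Lemma \ref{coer}, it follows that
\[
\D_\mu\zeta=\mathsf MV_\mu+t^{-1}\cO .
\]

After this substitution, $R_1$ and $R_2$ are linear in $V$, with coefficients bounded by $C/t$. Outside $\cR_s$ we have $V=\cO$, and there is nothing more to prove. In $\cR_s$, both $V-\pi_sV$ and $(d+|\Xi U|)V$ are $\cO$. It therefore suffices to take $V=e_s$, that is, $V_0=-\omega^\perp$ and $V_\lambda=\omega_\lambda\omega^\perp$, and to show that the result is $O((d+|\Xi U|)/t)$. We write $\approx$ for equality up to such errors.

We have $\mathsf M\omega^\perp=(\p_rb+\frac1{2t})\omega^\perp\approx\frac1{2t}\omega^\perp$. Also
\[
(\D_\mu Y^\lambda)\omega_\lambda=\D_\mu b\approx0,\qquad
(\D_\mu\Pi^{\beta\lambda})\omega_\lambda=(\D_\mu\ell)\omega_\beta-(1-\ell)\D_\mu\omega_\beta,
\]
and $\Pi^{\alpha\beta}\D_\alpha\omega_\beta=r^{-1}(1+G_\theta\cdot\omega^\perp)\approx t^{-1}$. Since $\Pi\omega=\ell\omega$, we obtain
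\[
R_1\approx-(1+b)\mathsf M\omega^\perp+t^{-1}\omega^\perp\approx0 .
\]

The last two terms of $R_2$ contain a factor $\D_\alpha b$ and a factor $\ell$ respectively, so both are $\approx0$. Finally, $\D_+=t^{-1}S+O(d+|\Xi U|)\nabla$ and $S\Pi=0$. Hence $R_2\approx0$.
\end{proof}

\begin{lemma}\label{gest}
Let $\varphi=\langle t-r/c\rangle^{-2}$. There is a constant $K_1$, independent of $\Lambda$, and a function $g'$ with $\|g'\|\lesssim t^{-11/10}\E$, such that
\[
|\mathbf g|\le g'+K_1\mathbf 1_{\cR_p}\,t^{-1/2}\varphi^{1/2}\sum_{|I'|\le N}d_p(U^{I'}).
\]
\end{lemma}

\begin{proof}
By linearity we may take $\mathbf f=\N(A,B)$, with $A=U^{I'}$ and $B=U^{I''}$. Here $|I''|\le N-1$, and $A$ or $B$ is low.

\emph{The region $\cR_s$.} Put $B_{+,j}=\p_jB_0+\omega_\alpha\p_jB_\alpha$ and $B_{\theta,j}=\omega^\perp_\alpha\p_jB_\alpha$. Both are $O(|\Xi\nabla B|)$. If $b$ is replaced by $1$ and $\ell$ by $0$, then by \eqref{N} the three entries of $\mathbf g$ become
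\begin{gather*}
(A_r-A_0)_jB_{+,j}+(A_\theta)_jB_{\theta,j}+A_q\nabla B_q,\\
\omega_\beta^\perp\big[(A_\theta)_jB_{+,j}-(A_0+A_r)_jB_{\theta,j}\big],\qquad
A_q(B_{+,j})_j-(A_0+A_r)\cdot\nabla B_q .
\end{gather*}
All these terms are $O(|\Xi A||\Xi\nabla B|)$, except for the one that contains the tangential part of $A_r-A_0$. That part multiplies
\[
\omega^\perp_jB_{+,j}=r^{-1}\big(\p_\theta(B_0+B_r)-B_\theta\big)=O\big(t^{-1}|\Xi\Omega^{\le1}B|\big).
\]
The replacement of $b$ and $\ell$ costs $O(d\,|\N(A,B)|)$, which we estimate by \eqref{nulls}. Altogether,
\[
|\mathbf g|\le C|\Xi A||\Xi\nabla B|+Ct^{-1}|A||\Xi\Omega^{\le1}B| .
\]
Whichever factor is low, \eqref{d1} and \eqref{d3} bound this in $L^2(\cR_s)$ by
\[
K(t^{-3/2}X^g+t^{-9/4}X_N)\lesssim t^{-3/2}\E .
\]

\emph{The region $\cR_0$.} Here $|\mathbf g|\le C|A||\nabla B|$. By Lemma \ref{dec}, the norm of this product is at most $Kt^{-7/4}X_N$ if $A$ is low, and at most $Kt^{-9/8}X^g$ if $B$ is low. Both bounds are $\lesssim t^{-11/10}\E$.

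\emph{The region $\cR_p$.} We use \eqref{nullp}. Suppose that $B$ is low. By \eqref{wt}, the term $d_p(A)|\nabla B|$ gives the sum in the statement. By \eqref{d3}, the other terms have norm at most $Kt^{-3/2}X^g$.

Suppose that $A$ is low. All terms except $|A||\Xi\nabla B|$ have norm at most $Kt^{-5/4}X^g$. For the remaining term, apply \eqref{lin1} to $(1-\psi)B$. This function vanishes in $\cR_s$, and $[\cL,\psi]=O(1/t)$ uniformly in $\kappa$. With \eqref{d2} we get
\[
\big\||A||\Xi\nabla B|\big\|_{L^2(\cR_p)}\lesssim t^{-1/2}\big(t^{-1}X^g+t^{-5/4}X_N\big)\lesssim t^{-23/20}\E .\qedhere
\]
\end{proof}

\subsection{Energy estimate for the modified energy}

\begin{proof}[Proof of Lemma \ref{top}]
Multiply \eqref{good} by $\rho\,\mathsf w\mathcal V$ and integrate by parts, using \eqref{id1}. Derivatives of $Y$ and $\Pi$ contribute at most $Ct^{-1}e_I^2$. Derivatives of $\mathsf w$ outside $\cR_p$ contribute at most $Kt^{-2}e_I^2$, since $|\p_t\mathsf w|+\kappa|\nabla\mathsf w|\lesssim t^{-2}$ there.

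In $\cR_p$ we have $\mathcal V=V$, and the derivatives of $\mathsf w$ contribute
\[
-\frac\Lambda2\int_{\cR_p}\rho\,\mathsf w\varphi\,\big\langle\big(\Id-c^{-1}\mathsf L(\omega)+c^{-1}\omega_j\mathsf A^j(U)\big)V,V\big\rangle\,dx .
\]
Here $\p_t+\mathsf L(\nabla)$ is the linear evolution operator, and $\mathsf A^j$ is restricted to the evolution equations. Both matrices are symmetric.

The eigenvalues of $\mathsf L(\omega)$ are $0,\pm1,\pm c$, and the eigenspace of $c$ is spanned by $e_p$. By Lemma \ref{null} and symmetry,
\[
|\langle\omega_j\mathsf A^j(U)V,V\rangle|\le C|U|\,d_p(V)^2+Cd_p(U)|V|^2 .
\]
Since $|U|$ is small and $d_p(U)\lesssim t^{-5/4}$, the contribution of $\cR_p$ is at most
\[
-\frac\Lambda4\int_{\cR_p}\rho\,\mathsf w\varphi\,d_p(V)^2dx+Kt^{-5/4}e_I^2 .
\]

Next, Lemma \ref{coer} gives $\frac d{dt}\|z\|\le\|\cO\|+Ct^{-1}\|z\|$. We use Lemmas \ref{Rest} and \ref{gest} for the right side of \eqref{good}, recalling that $\mathsf w\le3$ on the support of $R$. Put
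\[
\mathcal F^2=\sum_{|I|\le N}\int_{\cR_p}\rho\,\mathsf w\varphi\,d_p(U^I)^2dx .
\]
Summing over $I$, we obtain
\[
\frac12\frac d{dt}e^2+\frac\Lambda4\mathcal F^2\le\frac Ct\,e^2+Kt^{-11/10}e\,\E+C_kK_1t^{-1/2}\mathcal Fe .
\]
The constant $C$ is absolute. Indeed, the terms of size $1/t$ in the estimate for $e_I$ involve only $e_I$ itself.

Choose $\Lambda=(C_kK_1)^2$. The last term is then at most $\frac\Lambda4\mathcal F^2+t^{-1}e^2$. Hence, for an absolute integer $\gamma\ge1$,
\[
\frac{de}{dt}\le\frac\gamma t\,e+Kt^{-11/10}\E .
\]
On the other hand, \eqref{usual} and Lemma \ref{coer} give $X_N(t)\lesssim1+\int_{t_1}^ts^{-1/2}\E\,ds$. These two inequalities imply
\[
t^{-\gamma}\E(t)\lesssim1+\int_{t_1}^ts^{-11/10}\,s^{-\gamma}\E(s)\,ds .
\]
By Gronwall's inequality, $\E\lesssim t^\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
By \eqref{comm}, $\frac d{dt}\|U^I\|\le\|\N^I\|$. So \eqref{d2} gives
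\[
X_n(t)\lesssim1+\int_1^ts^{-5/4}X_{n+1}(s)\,ds,\qquad n\le N-1,\quad t\ge1 .
\]
Thus a bound $X_{n+1}\lesssim\jt^{a}$ with $a\ge1/5$ implies $X_n\lesssim\jt^{a-1/5}$. Starting from Lemma \ref{top}, we reach $X_{N-5\gamma-3}\lesssim1$.

Take $k_0=5\gamma+8$. For $k\ge k_0$ we have $N-5\gamma-3\ge k+3$, so $X_{k+3}\lesssim1$. Now \eqref{P1a} follows from \eqref{d2}, \eqref{trace} and \eqref{int}, and from Sobolev embedding for $t\le1$.

By \eqref{trace} and \eqref{d4},
\[
\M_k[U](t)\le C_k\sum_{|I|\le k+2}\|U^I(t)\|+Kt^{-1/4}.
\]
Integrating the second bound in \eqref{P1a} from $s$ to $t$ now gives \eqref{P1b}.
\end{proof}

\section{Proof of Proposition \ref{P2}}\label{s5}

The bound for $\M_{k+1}[U^{ac}]$ follows from conservation of energy and \eqref{ac3}, because $\QQ$ commutes with all the vector fields.

\subsection{Splitting the solution}
Define the shear part and the pressure part of $U$ by
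\[
U^s=(\PP v,\ \widetilde G,\ 0),\quad \widetilde G=G+\kappa^{-1}\nabla^2\Delta^{-1}q,\qquad U^p=(\QQ v,\ 0,\ cq/\kappa).
\]
Then $\|U-U^s-U^p\|_{H^k}\lesssim\kappa^{-1}$.

By \eqref{pairs} and \eqref{P1a}, $U^p$ solves the acoustic system of speed $c$, with a source that is $O(\jt^{-5/4})$ in $H^k$. So \eqref{ac3} gives
\begin{equation}\label{eta}
\|U-U^s\|_{W^{1,\infty}}\lesssim\eta(t):=\langle\kappa t\rangle^{-1/2}+\kappa^{-1},\qquad \int_0^t\eta\,ds\lesssim\kappa^{-1/2}\jt .
\end{equation}

The large terms cancel in the equation for $U^s$. Let $\mathcal A(u,G)=(\PP\p_\alpha G_\alpha,\nabla u)$; this operator is skew-adjoint on pairs with $\dv u=0$. Then
\begin{equation}\label{Us}
\|\p_tU^s-\mathcal AU^s\|_{H^k}\lesssim\jt^{-5/4},\qquad \|\dv\widetilde G_\alpha\|\lesssim\kappa^{-1},\qquad \tr\widetilde G=-\det G .
\end{equation}
By \eqref{sys}, \eqref{eta} and the bound on $\dv\widetilde G_\alpha$, the vector $U^s$ satisfies the first two lines of \eqref{inc} up to errors that are $O(\eta)$ in $L^2$. Its pressure is
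\[
\pi=\Delta^{-1}\p_i\p_j\big((\widetilde G_\alpha)_i(\widetilde G_\alpha)_j-(\PP v)_i(\PP v)_j\big).
\]
None of these facts involves $\bar U$.

\subsection{The shear part}
Let $D=U^s-\bar U$. The pressure $\bar\pi$ is given by the same formula as $\pi$, and $\tr\bar G=-\det\bar G$. Therefore
\begin{equation}\label{pi}
\|\pi-\bar\pi\|+\|\tr D\|\lesssim\jt^{-1/2}\|D\|+\kappa^{-1}.
\end{equation}
The quadratic terms in the equation for $D$ are $\N(\bar U,D)+\N(D,U^s)$, and $\p_j\mathsf A^j(\bar U)=0$.

The equation for $D$ has no pressure waves, so we may use the ghost weight on the slow cone, as in \cite{LSZ}. Let
\[
\phi=\arctan(r-t),\qquad \phi'=\langle r-t\rangle^{-2},\qquad y^2=\kappa^{-2}+\int e^\phi|D|^2dx .
\]
Since $\dv D_0=0$, integration by parts gives
\begin{multline*}
\frac{d}{dt}y^2+\int e^\phi\phi'\big(|D_0+D_r|^2+|D_\theta|^2\big)dx\\
\lesssim\eta y+\int\Big(\phi'|\pi-\bar\pi|\,d_s(D)+\phi'd_s(\bar U)|D|^2+|D||\N(D,U)|\Big)dx .
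\end{multline*}
Here we used \eqref{eta} and the bounds $|D_0\cdot\omega|\le d_s(D)$ and $|\omega_j\mathsf A^j(\bar U)|\le Cd_s(\bar U)$.

For $t\le1$ the right side is $O(\eta y+y^2)$. For $t\ge1$, Lemma \ref{dec}, \eqref{nulls} and \eqref{wt} give
\begin{align*}
\phi'd_s(\bar U)&\lesssim t^{-1}+\eta+|D|,\\
|\N(D,U)|&\lesssim t^{-1/2}(\phi')^{1/2}d_s(D)+(t^{-1}+\eta)|D| .
\end{align*}
In $\cR_p$ we have used $|\nabla U|\lesssim r^{-1/2}\lesssim\eta$, which follows from \eqref{trace}.

By \eqref{ds} and \eqref{pi}, the flux controls $\int\phi'd_s(D)^2dx$ up to an error $K(t^{-1}y^2+\eta y)$. Also $\|D\|_{L^\infty}\lesssim y^{1/2}$, since $D$ is bounded in $H^2$. The Cauchy--Schwarz inequality now yields
\[
y'\le K\big(\jt^{-1}y+y^{3/2}+\eta\big),\qquad y(0)\lesssim\delta .
\]
As long as $y\le\jt^{-2}$, Gronwall's inequality gives $y\le K\delta\jt^K$. If this condition first fails at time $t_*$, then $1\le K\delta\langle t_*\rangle^{K+2}$, and for $t\ge t_*$ we use the trivial bound $y\lesssim1$. After increasing $K$, we have on all of $[0,T]$
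\begin{equation}\label{shear}
\|U^s(t)-\bar U(t)\|\le K\delta\jt^K .
\end{equation}

\subsection{The pressure part}
Let $n$ be the first entry of $\N(U^s,U^s)$. By \eqref{eta}, the source in the acoustic system for $U^p$ is $(\QQ n,0)$, up to an error that is $O(\eta)$ in $L^2$. By \eqref{Us},
\[
\|n\|_{L^1}+\|n\|+\|\p_tn\|\lesssim1 .
\]
Consider the Duhamel integrals $\int_0^te^{\pm ic(t-s)|\nabla|}n(s)\,ds$. By Bernstein's inequality, the frequencies $|\xi|\le\kappa^{-1/2}$ contribute $O(\kappa^{-1/2}t)$ in $L^2$. For the other frequencies we integrate by parts in $s$, which gains a factor $(c|\xi|)^{-1}\le\kappa^{-1/2}$. Hence
\begin{equation}\label{press}
\|U^p(t)-U^{ac}(t)\|\lesssim\kappa^{-1/2}\jt .
\end{equation}
Together with \eqref{shear}, this proves Proposition \ref{P2}.\qed

\section{Asymptotic behavior of the solution}\label{s6}

\begin{proof}[Proof of parts \textup{(ii)} and \textup{(iii)} of the Main Theorem]
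Part (iii) follows from \eqref{P1a} and Duhamel's formula, since the linear evolution is unitary on $H^k$.

For part (ii), the first bound in \eqref{Us} gives
\begin{equation}\label{tail}
\|U^s(t)-e^{(t-t_0)\mathcal A}U^s(t_0)\|\lesssim t_0^{-1/4},\qquad t\ge t_0\ge1 .
\end{equation}
The same estimate holds for $U^p$, with the acoustic group in place of $e^{t\mathcal A}$. It also holds for $\bar U$: take $U(0)=\bar U(0)$ in \eqref{tail} and let $\kappa\to\infty$, using \eqref{shear}.

Use \eqref{shear} and \eqref{press} up to time $t_0$, and these three tail estimates afterwards. This gives
\[
\sup_{t\ge0}\|U-\bar U-U^{ac}\|\lesssim\delta\,t_0^K+t_0^{-1/4}.
\]
Choose $t_0=\delta^{-1/(K+1)}$, and interpolate with the uniform bound in $H^{k+3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
One direction of (a) is the Main Theorem. For the other, suppose that the solutions of \eqref{sys} with fixed incompressible data have $\M_{k+1}$ uniformly bounded. By Proposition \ref{P1}, every $\M_n$ is then uniformly bounded. By \eqref{Us}, so is $\p_tU^s$. Hence a subsequence of $U^s$ converges locally, together with its spatial derivatives, as $\kappa\to\infty$. By the first subsection of Section \ref{s5}, the limit solves \eqref{inc} with the given data. By \eqref{eta}, $U$ has the same limit in the sense of distributions. So the bounds on all the $\M_n$ pass to the limit. This proves (a) and the second claim in (b).

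Incompressible data that are close to $\bar U(0)$ in $\mathcal H_k$ satisfy \eqref{data} for all large $\kappa$. So openness follows from the Main Theorem and (a).

For (c), identify $\mathbb R^2$ with $\mathbb C$ and let $x=e^{i\vartheta(t,|X|)}X$. This map preserves area, and
\[
(\p_t^2-\Delta_X)x=\Big[i\Big(\p_t^2\vartheta-\p_r^2\vartheta-\frac3r\p_r\vartheta\Big)+(\p_r\vartheta)^2-(\p_t\vartheta)^2\Big]x .
\]
The first term vanishes, and the rest is the gradient of a radial function. So we have a solution of \eqref{inc}, with
\[
\bar v=(\p_t\vartheta)\,x^\perp,\qquad \bar F=(\Id+x^\perp\otimes\nabla\vartheta)\,e^{\vartheta\mathsf J}.
\]
A free wave in $\mathbb R^{1+4}$ with $C_c^\infty$ data is $O(\langle t+r\rangle^{-3/2}\langle t-r\rangle^{-3/2})$; see \cite[Section 6.2]{Hor}. This applies to every derivative of $S^m\vartheta$. Hence
\[
|\bar U^I|\le C_{I,\vartheta}\langle t+r\rangle^{-1/2}\langle t-r\rangle^{-3/2},
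\]
and $\bar U$ is dispersive. The rest state is the case $\vartheta=0$.
\end{proof}

\section*{Appendix: Other volumetric energies}

Let $W_\kappa=\frac12|F|^2+\kappa^2h(J)$, where $J=\det F$ and $h(J)=\frac12(J-1)^2+O(|J-1|^5)$ is smooth. Define
\[
q=\kappa\int_J^1\sqrt{h''(y)}\,dy .
\]
We show that the Main Theorem and Corollary \ref{cor} hold with this $q$. In \eqref{boot} we require $|q|/\kappa$ to be small in terms of $h$, which holds when $\kappa$ is large.

The system \eqref{sys} holds with $\kappa-q$ replaced by
\[
\kappa J\sqrt{h''(J)}=\kappa-q-\sigma,\qquad \sigma=\kappa^{-2}q^3\sigma_0(q/\kappa),
\]
where $\sigma_0$ is smooth. Moreover $J=1-q/\kappa+O(q^4/\kappa^4)$. Estimates \eqref{prod} and \eqref{prod2} remain true when the coefficients of $\Phi$ are smooth functions of $q/\kappa$. The proof changes in four places.

\begin{enumerate}
\item The nonlinearity gains the quartic terms $\sigma\nabla q$ and $\sigma\dv G_\mu$. They add $O(\jt^{-3/2}X_{|I|+1})$ to $\|\N^I\|$, and $O(\kappa^{-2})$ to the errors in Section \ref{s5}.

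\item In Step 1 of Lemma \ref{dec}, take $W=(\rho v,\rho G,\kappa(\rho-1))$. The flux $\rho q^2$ becomes $\kappa^2(\rho-1+h'(J))$, which is $q^2$ times a smooth function of $q/\kappa$.

\item The last identities in \eqref{id1} and \eqref{id2} become
\[
\tr G=J-1-\det G,\qquad \nabla w-(\dv w)\Id=G+(\rho-1)F .
\]
Both $\kappa(1-J)-q$ and $\kappa(\rho-1)F-q\,\Id$ are null, so Lemmas \ref{coer} and \ref{Rest} still hold. The trace in \eqref{Us} changes by $O(\kappa^{-4})$, which \eqref{pi} allows.

\item In \eqref{V} and \eqref{good} we keep $\sigma$ in the principal part. The new commutator terms have three low factors, at least two of which are derivatives of $q$. By \eqref{d3}, their norm is $O(t^{-3/2}X^g+t^{-3}X_N)$. The integrations by parts produce the additional coefficients $\nabla(\rho\sigma)$ and $\sigma\nabla\mathsf w$, which are $O(t^{-3/2})$.
\end{enumerate}
Each new error is bounded by one that is already present, so the rest of the argument applies as written.

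\end{document}
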